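\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\E}{\mathbf E}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\bulk}{\mathfrak B}
\newcommand{\bM}{\mathbf M}
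\newcommand{\bH}{\mathbf H}
\newcommand{\bS}{\bm\Sigma}
\newcommand{\sB}{\mathsf B}
\newcommand{\sx}{\mathsf x}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Eigenstate Thermalization Hypothesis for Few-Body Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 81Q50, 82B10, 82C10}
\keywords{Eigenstate Thermalization Hypothesis, few-body interaction, Dyson equation, Fock space, Quantum Unique Ergodicity}

\begin{document}

\begin{abstract}
We prove the strong Eigenstate Thermalization Hypothesis, at every non-zero temperature, for $n$ independent spins perturbed by a weak random interaction of fixed order $k$. With very high probability every few-body observable is diagonal in the bulk eigenbasis, with its thermal averages on the diagonal, up to an entrywise error that is polynomially small in $n$. There are no exceptional eigenvectors. In particular, every bulk eigenvector is locally a Gibbs state. This establishes the scenario of Deutsch~\cite{Deu} with a few-body interaction in place of a random matrix with independent entries. The interaction is all-to-all and $k$ is a large constant.
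\end{abstract}

\maketitle

\section{Introduction}

Statistical mechanics presupposes that a large isolated system forgets everything about its initial state except for the energy. In quantum mechanics this is a requirement on the eigenvectors, since these do not evolve at all. The \emph{Eigenstate Thermalization Hypothesis (ETH)} of Deutsch~\cite{Deu} and Srednicki~\cite{Sre} asserts that few-body observables cannot distinguish an eigenvector of an interacting Hamiltonian from the thermal state of the same energy; see~\cite{DKPR} for a review. In its \emph{strong} form it allows no exceptional eigenvector. The guiding example in~\cite{Deu} is an ideal gas with a weak interaction. The interaction is too small to affect the thermodynamics, but it should mix the product eigenvectors so thoroughly that all of them become thermal. To make the problem tractable, Deutsch replaced the interaction by a random matrix with independent entries.

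In this paper we dispense with this replacement. On $(\mathbf C^2)^{\otimes n}$, with Pauli matrices $X_j,Z_j$, we consider
\begin{equation}\label{H}
H=H_0+U+V=\frac12\sum_{j}h_jZ_j+\kappa\sum_{i<j}K_{ij}Z_iZ_j+g\sum_{1\le |S|\le k}J_SX_S,\qquad X_S:=\prod_{j\in S}X_j .
\end{equation}
Here $H_0$ is an ideal system of two-level atoms with random level spacings, $K_{ij}$ and $J_S$ are standard Gaussian variables, and $k$ does not depend on $n$. The couplings $\kappa,g$ are negative powers of $n$, and $\|U+V\|\to0$. Let $\lambda_i,\bm u_i$ be the eigenvalues and orthonormal eigenvectors of $H$. By Theorem~\ref{thm:eth}, for every $D>0$ there are $k$ and $g$ such that
\begin{equation}\label{ethintro}
\max_{i,j\,:\,\lambda_i,\lambda_j\in\text{bulk}}\bigl|\la \bm u_i,A\bm u_j\ra-\delta_{ij}\la A\ra_{\lambda_i}\bigr|\le n^{-D}
\end{equation}
holds with very high probability for all few-body observables with $\|A\|\le 1$. Here $\la A\ra_E$ is the microcanonical average, and the bulk covers any prescribed bounded range of inverse temperatures. Theorem~\ref{thm:gibbs} identifies the marginals of each $\bm u_i$ as Gibbs states. For instance, in \emph{every} bulk eigenvector \emph{every} atom is excited with the Fermi--Dirac probability $(1+e^{\beta h_j})^{-1}+O(n^{-1/2})$.

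For Wigner matrices the analogue of~\eqref{ethintro} was proven, with the optimal rate, by Cipolloni, Erd\H os and Schr\"oder~\cite{CES}. Their result has been extended to deformed Wigner matrices~\cite{CEHK}, Wigner-type matrices~\cite{ER1}, band matrices~\cite{ER2} and singular points of the density of states~\cite{EHR}. It has also been extended to translation invariant spin systems with interactions of maximal order~\cite{SHRE}. Deutsch's argument itself was developed in~\cite{Rei}. For macroscopic observables, free fermions and the Ising model have been shown to thermalize after a perturbation by a random matrix on the whole Hilbert space~\cite{RSTTV,Tas}. Viewed as many-body Hamiltonians, all these models contain exponentially many couplings, with terms acting on a macroscopic number of particles at once.

Much less is known for interactions of bounded order. The weak ETH, which discards a small fraction of the eigenvectors, holds for broad classes of translation invariant systems~\cite{BKL,Mor}. These classes include integrable systems, and exceptional eigenvectors occur even in non-integrable ones~\cite{SM}. Ideal gases with random few-body interactions are classical models in physics~\cite{AGKL,FI}. For one of them, thermalization of random product states was proven in a regime where ETH fails~\cite{HH}. For the Sachdev--Ye--Kitaev model, a mesoscopic local law and the first delocalization bounds are very recent~\cite{BC}. For certain Clifford Floquet circuits, ETH has been proven by algebraic methods, for all but two eigenvectors in~\cite{IL} and for all of them in~\cite{Tsu}. These circuits have no conserved energy, so only infinite temperature occurs. To our knowledge,~\eqref{ethintro} is the first proof of the strong ETH for a Hamiltonian with interactions of bounded order that covers all few-body observables and finite temperatures.

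We now describe the proof. As in~\cite{CES}, we read off ETH from a product $GAG$ of two resolvents $G=(H-E-\ii\eta)^{-1}$ with a centred observable $A$. For Wigner matrices $\eta$ can be taken almost as small as the level spacing, and it suffices to estimate traces. Here we can only reach $\eta=n^{-C}$. Such a window contains exponentially many eigenvalues, and a normalized trace does not notice a single exceptional eigenvector. We therefore estimate the \emph{operator norm} of $GAG$, in three steps.

First, $-GAG$ is the derivative at $a=0$ of $(H+aA-E-\ii\eta)^{-1}$, and for real $a$ this resolvent is bounded by $1/\eta$. If it is bounded merely by $e^{O(n)}$ for all \emph{complex} $|a|\le a_0$, then the two-constants theorem gives
\begin{equation}\label{idea}
\eta^2\|GAG\|\lesssim n\eta/a_0 .
\end{equation}
It thus suffices to find a crude bound for some $a_0\gg n\eta$. In particular we may lose the dimension $2^n$, so a second moment estimate is enough.

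Second, we view the $J_S$ as field operators on a Fock space and write $V=\sB+\sB^*$. If $M$ solves the associated Dyson equation, then the deformed operator equals $(1+\sB M)M^{-1}(1+M\sB^*)$, up to a term that exchanges the order of two collisions. Since the $X_S$ commute, there is no algebraic reason for this term to be small. It is small because of $U$: each collision detunes almost all others that were resonant before it. This effect is known in physics as spectral diffusion~\cite{GMPB}.

Third, for $|a|\gg\eta$ the deformed operator is no longer dissipative, and the factors have to be inverted by other means. We do so by solving a Poisson equation for the classical Markov chain given by Fermi's golden rule. This requires rapid mixing on a very thin energy shell, and counts of resonances that are valid at all $2^n$ configurations.

Several tools have predecessors. The first step is related to the use of complex interpolation in~\cite{SBT}. In free probability the factorization is exact, and it goes back to Lehner~\cite{Leh}; it is a relative of the non-backtracking method~\cite{BoC}. The mixing argument uses the balanced paths of Morris and Sinclair~\cite{MS}.

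The results are stated in Section~\ref{sec:main} and reduced to a bound on two resolvents in Section~\ref{sec:reduction}. Section~\ref{sec:deform} derives this bound from four propositions, which are proven in Sections~\ref{sec:fock}--\ref{sec:count}.

\subsection*{Notations and conventions}
Let $[n]=\{1,\dots,n\}$ and $\cQ=\{\pm1\}^n$, equipped with the Hamming distance. We identify the Hilbert space with $\ell^2(\cQ)$, and functions on $\cQ$ with multiplication operators, so that $Z_j=\sigma_j$. The configuration $\sigma^S$ is obtained from $\sigma$ by flipping the spins in $S$, and $f^S(\sigma):=f(\sigma^S)$. Inequalities between functions hold pointwise. An event has \emph{very high probability} if for every $D>0$ its probability exceeds $1-n^{-D}$ for large $n$.

We write $f\lesssim f'$ if $f\le Cf'$ with a constant that may depend on the fixed parameters $\alpha,L,\gamma,k,\epsilon,\ell$ introduced below. An exponent is called \emph{admissible} if it depends only on $\alpha$ and $L$. We write
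\[
f\preceq f'\quad\text{if}\quad f\le n^{C}f'\ \text{ for an admissible } C \text{ and all large } n,
\]
and use $O_\preceq$ accordingly. Constants and powers of $\log n$ are absorbed by $\preceq$. Our small parameter is $\Gamma=n^{-\gamma}$. Any fixed positive power of $\Gamma$ beats the factors hidden in $\preceq$ once $\gamma$ is large in terms of $\alpha$ and $L$, and we use this without comment.

\section{Main results}\label{sec:main}

\begin{assumption}\label{ass}
The variables $h_j,K_{ij},J_S$ in~\eqref{H} are independent. The $K_{ij}$ and $J_S$ are standard real Gaussian. The $h_j$ take values in $[1,2]$ and have densities bounded by $L$. The couplings are
\[
\kappa=n^{-\alpha},\qquad g^2=\Gamma n^{-k},\qquad \Gamma=n^{-\gamma},
\]
with fixed $\alpha\ge3$, $\gamma\ge\gamma_0$ and $k\ge300\gamma$, where $\gamma_0=\gamma_0(\alpha,L)$ is a sufficiently large constant.
\end{assumption}

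The parameter $\Gamma$ is the order of the total collision rate. We write $\cE:=H_0+U$ for the diagonal part of $H$. For fixed $\epsilon\in(0,1)$ we define the bulk and the microcanonical average by
\[
\bulk:=\bigl\{E:|E|\le(1-\epsilon)\|H_0\|\bigr\},\qquad
\la A\ra_E:=\frac{\Tr A\,\chi\bigl((\cE-E)/\Gamma\bigr)}{\Tr\chi\bigl((\cE-E)/\Gamma\bigr)},\qquad \chi(x):=(1-|x|)_+ .
\]
For fixed $\ell\in\mathbf N$, let $\mathcal A_\ell$ be the set of matrices with $\|A\|\le1$ that commute with all but at most $\ell$ of $Z_1,\dots,Z_n$. Up to normalization, it contains all observables acting on $\ell$ spins and all diagonal observables. The number $\ell$ may be larger than $k$.

\begin{theorem}[Eigenstate Thermalization Hypothesis]\label{thm:eth}
Let $H$ satisfy Assumption~\ref{ass} and let $A\in\mathcal A_\ell$ be deterministic. Then
\begin{equation}\label{eth}
\max_{i,j\,:\,\lambda_i,\lambda_j\in\bulk}\bigl|\la\bm u_i,A\bm u_j\ra-\delta_{ij}\la A\ra_{\lambda_i}\bigr|\le n^{-\gamma/500}
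\end{equation}
with very high probability, the probability bound being uniform in $A$. On the same event,
\begin{equation}\label{quasi}
\bigl|\la\psi,A\psi'\ra-\la A\ra_E\la\psi,\psi'\ra\bigr|\le n^{-\gamma/500}
\end{equation}
for all $E,E'\in\bulk$ and all unit vectors with $\|(H-E)\psi\|\le\Gamma^2$ and $\|(H-E')\psi'\|\le\Gamma^2$.
\end{theorem}

For $E\in\bulk$ let $\beta(E)\in\mathbf R$ be the solution of $E=-\frac12\sum_jh_j\tanh(\beta h_j/2)$.

\begin{theorem}[Eigenvectors are locally Gibbs states]\label{thm:gibbs}
Under Assumption~\ref{ass}, with very high probability,
\[
\max_{i\,:\,\lambda_i\in\bulk}\ \max_{\Delta\subset[n],\,|\Delta|\le\ell}\ \Bigl\|\Tr_{[n]\setminus\Delta}|\bm u_i\ra\la\bm u_i|-\bigotimes_{j\in\Delta}\frac{e^{-\beta(\lambda_i)h_jZ_j/2}}{2\cosh(\beta(\lambda_i)h_j/2)}\Bigr\|\lesssim\frac1{\sqrt n}.
\]
\end{theorem}

Since~\eqref{quasi} applies to approximate eigenvectors, it also bounds the thermalization time.

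\begin{corollary}[Thermalization in polynomial time]\label{cor:dyn}
In the setting of Theorem~\ref{thm:eth} the following holds with very high probability. For every unit vector $\psi$ in the range of $\bm 1_{\bulk}(H)$ and every $t_*\ge n^{4\gamma}$,
\[
\Bigl|\frac1{t_*}\int_0^{t_*}\la e^{-\ii tH}\psi,Ae^{-\ii tH}\psi\ra\dd t-\sum_{\lambda_i\in\bulk}|\la\bm u_i,\psi\ra|^2\la A\ra_{\lambda_i}\Bigr|\lesssim n^{-\gamma/500}.
\]
\end{corollary}

\begin{remark}[Stability]
By~\eqref{quasi}, the bound~\eqref{eth} holds simultaneously for all Hermitian $H'$ with $\|H'-H\|\le n^{-2\gamma}$. So the strong ETH holds on a ball of inverse polynomial radius in the space of all $k$-body Hamiltonians.
\end{remark}

\begin{remark}[Scope]
We have not optimized $k$ or the exponents. The proof needs a large $k$, all-to-all couplings and a polynomially weak interaction. It does not cover two-body or geometrically local Hamiltonians. The error in~\eqref{eth} is polynomial in $n$, whereas an exponentially small error is expected~\cite{DKPR}.
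\end{remark}

\section{Thermal eigenvectors: Proof of Theorems~\ref{thm:eth}--\ref{thm:gibbs}}\label{sec:reduction}

Set $G(z):=(H-z)^{-1}$ and $\nu:=\Gamma^{1/200}$. The main input is the following norm bound.

\begin{proposition}[Two resolvents]\label{prop:2G}
Let $f_0\colon\cQ\to[-1,1]$, $E_1,E_2\in\mathbf R$ and $T\subset[n]$ with $|T|\le\ell$ be deterministic. With very high probability the following holds whenever $E_1,E_2\in\bulk$, where $z_i:=E_i+\ii\eta$.
\begin{enumerate}
\item[(i)] If $T=\emptyset$, $E_1=E_2$ and $\eta=\nu\Gamma$, then $\eta^2\|G(z_1)(f_0-\la f_0\ra_{E_1})G(z_1)\|\preceq\nu^{1/2}$.
\item[(ii)] If $T\neq\emptyset$ or $|E_1-E_2|\ge\nu\Gamma$, and if $\eta=\nu^5\Gamma$, then $\eta^2\|G(z_1)f_0X_TG(z_2)\|\preceq\nu^{1/2}$.
\end{enumerate}
\end{proposition}

We also need two facts about the microcanonical average, which are proven in Appendix~\ref{app}. Let $\la\cdot\ra^{\beta}$ denote the Gibbs state of $H_0$ at inverse temperature $\beta$.

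\begin{lemma}\label{lem:ens}
With very high probability, for all $E,E'\in\bulk$ and all $\|A\|\le1$,
\begin{equation}\label{lip}
|\la A\ra_E-\la A\ra_{E'}|\preceq\Gamma^{-2}|E-E'| .
\end{equation}
Moreover $|\la A\ra_E-\la A\ra^{\beta(E)}|\lesssim n^{-1/2}$ if $A$ acts on at most $\ell$ spins.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:eth}--\ref{thm:gibbs}]
Every $A\in\mathcal A_\ell$ is a sum of at most $2^\ell$ terms $f_0X_T$ with $|T|\le\ell$, where $f_0(\sigma)=A_{\sigma,\sigma^T}$ is bounded by one. It suffices to treat one such term with $f_0$ real. We apply Proposition~\ref{prop:2G} to $f_0$ and to the constant function $1$, for all $E_1,E_2\in\Gamma^3\mathbf Z\cap[-n,n]$. Given $E,E'$, choose grid points $E_1,E_2\in\bulk$ within $\Gamma^3$ of them. For any matrix $A'$ and non-real $z,z'$,
\begin{equation}\label{sandwich}
|\la\psi,A'\psi'\ra|\le\|(H-\bar z)\psi\|\,\|G(z)A'G(z')\|\,\|(H-z')\psi'\|.
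\end{equation}
If $T=\emptyset$ and $|E_1-E_2|<\nu\Gamma$, we take $z=z'=E_1+\ii\nu\Gamma$ and use (i) and~\eqref{lip}. Otherwise we take $z=z_1$, $z'=z_2$ and use (ii). In that case either $T\ne\emptyset$ and $\la f_0X_T\ra_E=0$, or (ii) also bounds $\la\psi,\psi'\ra$. The outer factors in~\eqref{sandwich} are always at most $3\eta$. Hence the left side of~\eqref{quasi} is $O_\preceq(\Gamma^{1/400})$. This proves~\eqref{quasi}, of which~\eqref{eth} is a special case.

Theorem~\ref{thm:gibbs} follows from~\eqref{eth} and Lemma~\ref{lem:ens} by a union bound over the Pauli strings on at most $\ell$ sites.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dyn}]
Fix a Schwartz probability density $\varphi$ with Fourier support in $[-1,1]$. Convolving the uniform law on $[0,t_*]$ with $\Gamma^3\varphi(\Gamma^3\,\cdot)$ changes the time average by $O(\Gamma)$. Write $\psi=\sum_I\psi_I$ according to a partition of the spectrum into intervals of length $\Gamma^3$. Only equal or adjacent intervals $I,I'$ contribute to the new average of $A-\sum_{\lambda_i\in\bulk}\la A\ra_{\lambda_i}|\bm u_i\ra\la\bm u_i|$. By~\eqref{quasi} and~\eqref{lip}, each such pair contributes $O(n^{-\gamma/500})\|\psi_I\|\|\psi_{I'}\|$.
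\end{proof}

\section{Non-Hermitian deformation: Proof of Proposition~\ref{prop:2G}}\label{sec:deform}

From now on we work on the very high probability event $\max|K_{ij}|\le\log n$, on which $\|U\|\le n^{-1}\log n$.

\subsection{Resonances}
Set $\delta:=\epsilon/10$ and $d_*:=\lceil k/8\rceil$. A configuration is \emph{balanced} if it has at least $\delta n$ spins of each sign. Since $\|H_0\|\pm H_0(\sigma)=\sum_{j:\sigma_j=\pm1}h_j$, every configuration with energy within $10k$ of $\bulk$ is balanced.

\begin{proposition}[Resonance counts]\label{prop:count}
With very high probability the following holds for all $\sigma\in\cQ$, $y,y'\in\mathbf R$ and $d_*\le d\le k$. We have
\begin{equation}\label{R1}
\#\{S:|S|\le d,\ |\cE(\sigma^S)-y|\le\Gamma\}\preceq n^d\Gamma .
\end{equation}
If $1\le|T'|\le k+\ell$, then
\begin{equation}\label{R2}
\#\{S:|S|\le k,\ |\cE(\sigma^S)-y|\le\Gamma,\ |\cE(\sigma^{S\triangle T'})-y'|\le\Gamma\}\preceq n^k\Gamma^2 .
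\end{equation}
If $\sigma$ is balanced, $|y-\cE(\sigma)|\le d/2$ and $|T'|\le k$, then
\begin{equation}\label{R3}
\#\{S:|S|=d,\ S\cap T'=\emptyset,\ |\cE(\sigma^S)-y|\le\Gamma/2\}\succeq n^d\Gamma .
\end{equation}
\end{proposition}

The self-energy operator of $V$ acts on scalar or matrix valued functions by
\[
\cS[f]:=g^2\sum_{1\le|S|\le k}f^S,\qquad\text{so that}\qquad\Gamma\lesssim\cS[1]\le\Gamma .
\]
Let $\mu_E:=(|\cE-E|+\Gamma)^{-1}$. Summing~\eqref{R1} and~\eqref{R2} over windows of length $\Gamma$ gives
\begin{equation}\label{Smu}
\cS[\mu_E]\preceq\Gamma,\qquad\cS[\mu_E\,\mu_{E'}^{T'}]\preceq\Gamma\quad\text{for }1\le|T'|\le k+\ell .
\end{equation}
For $E\in\bulk$ let $\Theta_\varrho:=\{\sigma:|H_0(\sigma)-E|\le\varrho\}$. If $2\le\varrho\le5k$, each point of $\Theta_{\varrho+1}\setminus\Theta_\varrho$ has at least $\delta n$ nearest neighbours in $\Theta_\varrho$. Moreover,~\eqref{R3} with $d=k$ and $y=E$ applies at each point of $\Theta_2$. Double counting therefore yields
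\begin{equation}\label{shell}
|\Theta_{5k}|\lesssim|\Theta_2|,\qquad\sum_\sigma\chi\bigl((\cE(\sigma)-E)/\Gamma\bigr)\succeq\Gamma|\Theta_2| .
\end{equation}

\subsection{The Dyson equation}
We construct an explicit approximate solution. Set $\zeta:=\Gamma^{1/8}$ and $s_0:=\Gamma^{3/8}$. On an enlarged probability space write $U=U'+U''$, where $U',U''$ are independent and of the same form as $U$, with $\kappa$ replaced by $(\kappa^2-s_0^2)^{1/2}$ and $s_0$. With very high probability $\|U''\|\le n^3s_0\ll\zeta$. Define
\[
\Sigma_E:=\cS\bigl[(H_0+U'-E-\ii\zeta)^{-1}\bigr].
\]
This function does not depend on $U''$.

Fix the data of case (i) or (ii) of Proposition~\ref{prop:2G}, and let $\theta:=\eta/\Gamma\in\{\nu,\nu^5\}$. Put
\[
x_1:=\cE-E_1,\qquad x_2:=\cE^T-E_2,\qquad\Sigma_1:=\Sigma_{E_1},\qquad\Sigma_2:=\Sigma_{E_2}^T,
\]
and for $i=1,2$ put
\[
M_i:=\frac1{x_i-\ii\eta-\Sigma_i},\qquad r_i:=\eta+\Im\Sigma_i,\qquad\mu_i:=\frac1{|x_i|+\Gamma},\qquad\mu:=\mu_1+\mu_2 .
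\]
Then $\Im M_i=r_i|M_i|^2$, and
\begin{equation}\label{apriori}
|\Sigma_i|\preceq\Gamma,\qquad\eta\le r_i\preceq\Gamma,\qquad r_i\succeq\Gamma\ \text{ on }\{|x_i|\le1\},\qquad\mu_i\preceq|M_i|\preceq\mu_i .
\end{equation}
The first two bounds follow from~\eqref{Smu}. The third follows from~\eqref{R3}, summed over windows covering $[E_i-\zeta,E_i+\zeta]$. The last one is a consequence of the others.

Let $f:=f_0-t$ with $t\in[-1,1]$, and let $\sx:=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Since $X_T$ commutes with $V$, the deformed operator on $\ell^2(\cQ)\otimes\mathbf C^2$ takes the form
\[
\bH_a:=\begin{pmatrix}H-E_1&af\\af&X_THX_T-E_2\end{pmatrix}=\diag(x_1,x_2)+af\sx+V,\qquad a\in\mathbf C .
\]
With $\bS:=\diag(\Sigma_1,\Sigma_2)$ and $\bM_a:=\bigl(\diag(M_1^{-1},M_2^{-1})+af\sx\bigr)^{-1}$ we have
\begin{equation}\label{HM}
\bH_a-\ii\eta=\bM_a^{-1}+\bS+V .
\end{equation}
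Set $a_1:=n^{-C_1}(\eta\Gamma)^{1/2}$. By~\eqref{apriori} we may choose the admissible exponent $C_1$ so large that $a_1|M_i|\le1/4$ everywhere and
\begin{equation}\label{Z}
r_1r_2\ge100a_1^2\qquad\text{on }\ \mathcal Z:=\{\min(|x_1|,|x_2|)\le1\}.
\end{equation}
For $|a|\le a_1$ the $2\times2$ matrices $\bM_a(\sigma)$ are then complex symmetric and satisfy, pointwise in $\sigma$,
\begin{equation}\label{Ma}
\|\bM_a\|\preceq\mu,\qquad\|\bM_a-\bM_0\|\lesssim|a||M_1M_2| .
\end{equation}

\begin{proposition}[Approximate Dyson equation]\label{prop:dyson}
With very high probability, for all $|a|\le a_1$ and $|t|\le1$,
\begin{equation}\label{dyson}
\|\cS[\bM_a]-\bS\|\preceq\Gamma^{9/8}.
\end{equation}
Moreover, for $\varphi\in\{f_0,1\}$,
\begin{equation}\label{tent}
\bigl|\cS\bigl[\varphi\cdot\bigl(\Im M_1-\pi\Gamma^{-1}\chi(x_1/\Gamma)\bigr)\bigr]\bigr|\preceq\Gamma^{5/4}.
\end{equation}
\end{proposition}

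The error in~\eqref{dyson} is much smaller than $\eta\ge\Gamma^{41/40}$. The next two propositions hold for every realization of $h,U',U''$ for which the preceding estimates are valid.

\begin{proposition}[Stability]\label{prop:stab}
In case (i) there are $t\in[-1,1]$ with $|t-\la f_0\ra_{E_1}|\preceq\Gamma^{1/4}$ and a function $F$ such that
\[
|F|\preceq1,\qquad|F-\cS[\overline{M_1}M_2F]-f|\preceq\nu .
\]
In case (ii), with $t=0$, the equation $F-\cS[\overline{M_1}M_2F]=f$ has a solution with $|F|\preceq\nu^{-2}$.
\end{proposition}

\begin{proposition}[Crude resolvent bound]\label{prop:res}
Let $0<a_0\le a_1$. Suppose that for each $|a|\le a_0$ there is a function $W$ on $\cQ$, with values in the Hermitian $2\times2$ matrices, such that
\begin{equation}\label{W}
0\le W\preceq\Gamma,\qquad\cS[\bM_a^*W\bM_a]\le W-\eta/2 .
\end{equation}
Then, with probability at least $1-e^{-n}$ with respect to $J$, the operator $\bH_a-\ii\eta$ is invertible for all $|a|\le a_0/2$ and $\|(\bH_a-\ii\eta)^{-1}\|\le2e^n$.
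\end{proposition}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:2G}]
Take $t$ and $F$ from Proposition~\ref{prop:stab}. Put $\Lambda:=1$ in case (i) and $\Lambda:=\nu^{-2}$ in case (ii), so that $\Lambda\theta^{1/2}=\nu^{1/2}$ in both cases. Let $a_0:=n^{-C_2}a_1/\Lambda$ with a large admissible $C_2$. For $|a|\le a_0$ define
\[
W:=\mathbf r+(\Im a)(\mathbf F-f\sx),\qquad\mathbf r:=\diag(r_1,r_2),\qquad\mathbf F:=\begin{pmatrix}0&F\\\overline F&0\end{pmatrix}.
\]
We verify~\eqref{W}. Clearly $\|W\|\preceq\Gamma$. We have the identity $\bM_a^*(\mathbf r-(\Im a)f\sx)\bM_a=\Im\bM_a$, and~\eqref{dyson} gives $\cS[\Im\bM_a]=\mathbf r-\eta+O_\preceq(\Gamma^{9/8})$. Therefore
\[
W-\cS[\bM_a^*W\bM_a]=\eta+(\Im a)\bigl(\mathbf F-f\sx-\cS[\bM_a^*\mathbf F\bM_a]\bigr)+O_\preceq(\Gamma^{9/8}).
\]
At $a=0$ the bracket is $O_\preceq(\theta)$ by Proposition~\ref{prop:stab}. By~\eqref{Ma} and $\cS[\mu^3]\preceq\Gamma^{-1}$, it differs from this value by $O_\preceq(\Lambda|a|/\Gamma)$. The middle term is thus $O_\preceq(n^{-C_2}\eta)$, with an implicit exponent independent of $C_2$. For large $C_2$ we obtain
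\begin{equation}\label{W2}
W-\cS[\bM_a^*W\bM_a]\ge3\eta/4 .
\end{equation}
It remains to check that $W\ge0$. The off-diagonal entries of $W$ are bounded by $3a_1$, so $W\ge0$ on $\mathcal Z$ by~\eqref{Z}. Outside $\mathcal Z$ we have $\|\bM_a^*W\bM_a\|\preceq\Gamma$. Hence $\cS[\bM_a^*W\bM_a]\ge-O_\preceq(\Gamma^2)$, and~\eqref{W2} shows that $W\ge0$ everywhere.

We now work on the event of Proposition~\ref{prop:res}. For unit vectors $\bm v,\bm v'$ the function
\[
\phi(a):=\eta\la\bm v,(\bH_a-\ii\eta)^{-1}\bm v'\ra
\]
is analytic and bounded by $e^n$ on the disc $|a|\le a_0/2$. For real $a$ it is bounded by one, since $\bH_a$ is then Hermitian. In each half disc, the harmonic measure of the arc seen from a point with $|a|\le a_0/4$ is $O(|\Im a|/a_0)$. The two-constants theorem gives $\log|\phi(a)|\le Cn|\Im a|/a_0$ at such points. Cauchy's estimate on the circle $|a|=a_0/(4n)$ yields $|\phi'(0)|\lesssim n/a_0$.

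The upper right block of the derivative of $(\bH_a-\ii\eta)^{-1}$ at $a=0$ is $-G(z_1)fX_TG(z_2)X_T$. Consequently
\[
\eta^2\|G(z_1)fX_TG(z_2)\|\lesssim n\eta/a_0\preceq\Lambda\theta^{1/2}=\nu^{1/2}.
\]
In case (i), replacing $t$ by $\la f_0\ra_{E_1}$ costs only $O_\preceq(\Gamma^{1/4})$.
\end{proof}

\section{Factorization in Fock space: Proof of Proposition~\ref{prop:res}}\label{sec:fock}

In this section only $J$ is random. Using the Hermite polynomials as a basis, we identify the space $\mathcal F$ of square integrable functions of $J$ with a bosonic Fock space. Multiplication by $J_S$ becomes $b_S+b_S^*$, where $[b_S,b_{S'}^*]=\delta_{SS'}$. The number operator is $\cN=\sum_Sb_S^*b_S$, and the vacuum is the constant function $1$. On $\ell^2(\cQ)\otimes\mathbf C^2\otimes\mathcal F$ we have
\[
V=\sB+\sB^*,\qquad\sB:=g\sum_SX_S\otimes b_S .
\]
For a matrix valued function $Y$ on $\cQ$ the commutation relations give
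\begin{equation}\label{BYB}
\sB Y\sB^*=\cS[Y]+\Ex[Y],\qquad\Ex[Y]:=g^2\sum_{S,S'}X_SYX_{S'}\otimes b_{S'}^*b_S .
\end{equation}
The exchange term $\Ex[Y]$ commutes with $\cN$. Put $w:=\mu^{1/2}$.

\begin{lemma}\label{lem:ex}
Let $m\ge1$ and $\|Y\|\le\mu$ pointwise. On the subspace $\{\cN\le m\}$ we have $\|w\Ex[Y]w\|\preceq m\Gamma$ and $\|w\sB^*\|^2\preceq m\Gamma$.
\end{lemma}

\begin{proof}
We regard vectors as functions on $\cQ$ with values in $\mathbf C^2\otimes\mathcal F$. Substituting $\sigma=\tau^{S'}$ in the sum over configurations, we get
\[
|\la\Psi,w\Ex[Y]w\Psi'\ra|\le\sum_\tau\sum_{S,S'}\mathcal K_\tau(S,S')\,\|(b_{S'}\Psi)(\tau^{S'})\|\,\|(b_S\Psi')(\tau^S)\|,
\]
with the symmetric kernel $\mathcal K_\tau(S,S'):=g^2w(\tau^S)\mu(\tau^{S\triangle S'})w(\tau^{S'})$. Since $\sum_S\|b_S\Psi\|^2\le m\|\Psi\|^2$, it suffices to show that $\|\mathcal K_\tau\|\preceq\Gamma$.

If $S\ne T$, then $S$ and $S\triangle T$ are both non-empty. The second bound in~\eqref{Smu} then applies to all four terms of $\mu^S\mu$, so that
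\[
\sum_{S'}\mathcal K_\tau(S,S')w(\tau^{S'})=w(\tau^S)\,\cS[\mu^S\mu](\tau)\preceq\Gamma\,w(\tau^S).
\]
By Schur's test, the kernel with the row and column of $T$ removed has norm $O_\preceq(\Gamma)$. That row and column, if present, have $\ell^2$-norm at most $4g^2\Gamma^{-2}n^{k/2}\le\Gamma$. This proves the first claim.

For the second claim let $A_S:=gwX_S$, so that $\sum_SA_S^*A_S=\cS[\mu]\preceq\Gamma$. By Cauchy--Schwarz,
\[
\|w\sB^*\Psi\|^2=\sum_S\|A_S\Psi\|^2+\sum_{S,S'}\la A_Sb_{S'}\Psi,A_{S'}b_S\Psi\ra\le(1+m)\|\cS[\mu]\|_\infty\|\Psi\|^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:res}]
Fix $|a|\le a_0$ and write $\bM=\bM_a$. Let $P=n^C$ with a sufficiently large admissible $C$, and set
\[
\vartheta:=\frac\theta{16P},\qquad m:=\Bigl\lceil\frac{n^2}\vartheta\Bigr\rceil,\qquad\iota:=\frac\theta{4Pm}.
\]
Thus $m\preceq\theta^{-1}$ and $\iota\succeq\theta^2$. In Steps 1 and 2 all operators act on the finite dimensional space $\{\cN\le m\}$. We denote by $\sB_m$ the restriction of $\sB$ to this space, so that $\sB_m^*=\sB^*\bm1(\cN<m)$.

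\emph{Step 1: a contraction.} Define $\|\Psi\|_*^2:=\la\Psi,W\Psi\ra+\iota\|w^{-1}\Psi\|^2$. Since $\mu\le2/\Gamma$, we have
\begin{equation}\label{equiv}
\theta\|w^{-1}\Psi\|\preceq\|\Psi\|_*\preceq\|w^{-1}\Psi\|,
\end{equation}
and also $\|\bM^*W\bM\|\preceq\mu$ and $\|w^{-1}\bM\|\preceq w$ pointwise. Dropping the cutoff in $\sB_m^*$ can only increase $\|\bM\sB_m^*\Psi\|_*$. Hence~\eqref{BYB},~\eqref{W} and Lemma~\ref{lem:ex} give
\begin{align*}
\|\bM\sB_m^*\Psi\|_*^2&\le\la\Psi,(W-\eta/2)\Psi\ra+Pm\Gamma\|w^{-1}\Psi\|^2+\iota Pm\Gamma\|\Psi\|^2\\
&\le\la\Psi,(W-\eta/4)\Psi\ra+\frac\iota2\|w^{-1}\Psi\|^2\le(1-4\vartheta)\|\Psi\|_*^2 .
\end{align*}
Here we used $\iota Pm\Gamma=\eta/4$, $\theta\ge\Gamma^{1/40}$ and $W\le P\Gamma$. Thus $e^\vartheta\bM\sB_m^*$ has norm at most $e^{-\vartheta}$ with respect to $\|\cdot\|_*$. Summing the geometric series and using~\eqref{equiv}, we obtain the first of the bounds
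\begin{equation}\label{factors}
\|w^{-1}(1+e^\vartheta\bM\sB_m^*)^{-1}w\|\preceq\theta^{-2},\qquad\|w(1+e^{-\vartheta}\sB_m\bM)^{-1}w^{-1}\|\preceq\theta^{-2}.
\end{equation}
The first bound also holds with $e^{-\vartheta}$ in place of $e^\vartheta$. The second follows from this by transposition, because $\sB_m$ is real and $\bM$ is symmetric.

\emph{Step 2: the truncated operator.} Consider
\[
\mathbf D_a:=\bM^{-1}+\bm1(\cN<m)\bS+\sB_m+\sB_m^* ,
\]
which is affine in $a$. By~\eqref{BYB},
\[
e^{\vartheta\cN}\mathbf D_ae^{-\vartheta\cN}=\mathbf Q-\mathbf R,\qquad\mathbf Q:=(1+e^{-\vartheta}\sB_m\bM)\,\bM^{-1}(1+e^\vartheta\bM\sB_m^*),
\]
where $\mathbf R:=\bm1(\cN<m)\bigl(\cS[\bM]-\bS+\Ex[\bM]\bigr)$. From~\eqref{factors} and $\|w^{-1}\bM w^{-1}\|\preceq1$ we get
\[
\|(w\mathbf Qw)^{-1}\|\preceq\theta^{-4}\le\Gamma^{-1/10}.
\]
From~\eqref{dyson} and Lemma~\ref{lem:ex} we get $\|w\mathbf Rw\|\preceq\Gamma^{1/8}+m\Gamma\preceq\Gamma^{1/8}$. A Neumann series now shows that $\mathbf D_a$ is invertible, with
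\begin{equation}\label{CT}
\|e^{\vartheta\cN}\mathbf D_a^{-1}e^{-\vartheta\cN}\|\le\Gamma^{-2}.
\end{equation}

\emph{Step 3: a parametrix.} For a unit vector $\bm v\in\ell^2(\cQ)\otimes\mathbf C^2$, the vector $\Psi:=\mathbf D_a^{-1}(\bm v\otimes1)$ is a polynomial in $J$. We write it as $\mathbf G_a(J)\bm v$, which defines a random matrix $\mathbf G_a$ that is analytic in $a$. By~\eqref{HM},
\[
(\bH_a-\ii\eta)\Psi=\bm v\otimes1+(\bS+\sB^*)\bm1(\cN=m)\Psi .
\]
By~\eqref{CT} we have $\|\Psi\|\le\Gamma^{-2}$ and $\|\bm1(\cN=m)\Psi\|\le\Gamma^{-2}e^{-n^2}$. Summing over an orthonormal basis of vectors $\bm v$ gives, in the Hilbert--Schmidt norm,
\[
\E\|\mathbf G_a\|_{\mathrm{HS}}^2\le2^{n+1}\Gamma^{-4},\qquad\E\|(\bH_a-\ii\eta)\mathbf G_a-1\|_{\mathrm{HS}}^2\le e^{-n^2}.
\]
Both squared norms are subharmonic in $a$. Their suprema over $|a|\le a_0/2$ are therefore at most four times their averages over $|a|\le a_0$. By Markov's inequality, with probability at least $1-e^{-n}$ we have $\|\mathbf G_a\|\le e^n$ and $\|(\bH_a-\ii\eta)\mathbf G_a-1\|\le1/2$ for all $|a|\le a_0/2$. This proves the claim.
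\end{proof}

\section{The golden rule chain: Proof of Proposition~\ref{prop:stab}}\label{sec:stab}

\subsection{Mixing on the energy shell}
Case (i) rests on the following Poincar\'e inequality.

\begin{lemma}\label{lem:poinc}
Let $E\in\bulk$ and $\Omega:=\{|\cE-E|\le\Gamma\}$. For $\varphi\colon\Omega\to\mathbf R$ let $\cD(\varphi)$ be the sum of $|\varphi(\sigma)-\varphi(\sigma')|^2$ over all pairs in $\Omega$ at distance at most $k$. Then
\[
\min_c\sum_{\Omega}|\varphi-c|^2\preceq\frac{\cD(\varphi)}{n^k\Gamma}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the thick shell.} We claim that every function $\Phi$ on $\Theta_6$ satisfies
\begin{equation}\label{thick}
\frac1{|\Theta_2|}\sum_{\tau,\tau'\in\Theta_2}|\Phi(\tau)-\Phi(\tau')|^2\preceq\sum_{\tau\sim\tau'\in\Theta_6}|\Phi(\tau)-\Phi(\tau')|^2,
\end{equation}
where $\sim$ denotes nearest neighbours. The argument is due to Morris and Sinclair~\cite{MS}; we include it for completeness.

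Let $\tau,\tau'\in\Theta_2$ differ on a set $I$ of size $m$. Flipping $j\in I$ changes $H_0$ by $-\tau_jh_j$. Let $m_\pm$ be the number of positive and negative increments, and let $w_\pm$ be the moduli of their sums, so that $|w_+-w_-|\le4$. Order each of the two lists uniformly at random. Condition on the event that, for all $j$, the sum of the first $j$ moduli in each list is within $2(\min(j,m_\pm-j)\log n)^{1/2}$ of its mean. By Hoeffding's inequality this event has probability at least $1/2$. Now merge the lists, taking a positive increment if the running sum is non-positive and a negative one otherwise, and appending the rest when one list is exhausted. The running sum stays in $[-4,4]$, so we obtain a random path from $\tau$ to $\tau'$ in $\Theta_6$.

We show that any $I'\subset I$ of size $j$ is an initial segment with probability $O_\preceq\bigl(\binom mj^{-1}\bigr)$. We may assume $m\ge20$ and $0<j<m$. Let $I'$ contain $j_\pm$ elements of the two lists, and put $p=j/m$, $p_\pm=j_\pm/m_\pm$. The probability is at most $2\binom{m_+}{j_+}^{-1}\binom{m_-}{j_-}^{-1}$. Since $w_\pm\ge m/3$, it vanishes unless $(p_+-p_-)^2\le Cp(1-p)m^{-1}\log n$, with an absolute constant $C$. In that case the entropy bounds on binomial coefficients give
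\[
\binom{m_+}{j_+}\binom{m_-}{j_-}\binom mj^{-1}\ge\frac1{(n+1)^2}\exp\Bigl(-\sum_\pm\frac{m_\pm(p_\pm-p)^2}{p(1-p)}\Bigr)\succeq1 .
\]

Suppose that the path visits $\xi=\tau^{I'}$. Then $\hat\xi:=\tau+\tau'-\xi$ belongs to $\Theta_{10}$, and $(\xi,\hat\xi,I')$ determines $(\tau,\tau')$. Summing over $I'$ and $\hat\xi$, the expected number of paths through $\xi$ is $O_\preceq(|\Theta_{10}|)=O_\preceq(|\Theta_2|)$, by~\eqref{shell}. Cauchy--Schwarz along the paths proves~\eqref{thick}.

\emph{Step 2: extension to the thick shell.} Write $d=d_*$. For $\tau\in\Theta_6$ let $\Omega_\tau$ be the set of points of $\Omega$ at distance exactly $d$ from $\tau$. By~\eqref{R1} and~\eqref{R3} we have $n^d\Gamma\preceq|\Omega_\tau|\preceq n^d\Gamma$. Let $\Phi(\tau)$ be the value of $\varphi$ at a uniformly random point of $\Omega_\tau$, chosen independently for different $\tau$. Let $c$ be the average of $\E\Phi$ over $\Theta_2$.

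The expectation of the left side of~\eqref{thick} is at least $\sum_{\Theta_2}\E|\Phi-c|^2$. Summing~\eqref{R3} over windows in $[E-1,E+1]$ shows that each $\sigma\in\Omega$ belongs to $\Omega_\tau$ for $\succeq n^d$ points $\tau\in\Theta_2$.

On the right side of~\eqref{thick}, consider $\sigma,\sigma'\in\Omega$ at distance $j\le2d+1$. If $\sigma\in\Omega_\tau$ and $\sigma'\in\Omega_{\tau'}$ with $\tau\sim\tau'$, then $\tau$ differs from $\sigma$ at no fewer than $\lfloor j/2\rfloor$ of the sites where $\sigma'$ does. Hence there are $O(n^{d+1-\lfloor j/2\rfloor})$ such pairs $(\tau,\tau')$. Denoting by $\cD_j$ the sum of $|\varphi(\sigma)-\varphi(\sigma')|^2$ over pairs in $\Omega$ at distance $j$, we obtain
\begin{equation}\label{Dj}
\frac1\Gamma\sum_\Omega|\varphi-c|^2\preceq\frac1{(n^d\Gamma)^2}\sum_{j=1}^{2d+1}n^{d-j/2}\cD_j .
\end{equation}

\emph{Step 3: midpoints.} Split the set on which $\sigma$ and $\sigma'$ differ into $I_1,I_2$, of sizes $\lceil j/2\rceil$ and $\lfloor j/2\rfloor$. Apply~\eqref{R3} at $\sigma^{I_1}$, whose energy is within $2d+3$ of $E$. There are $\succeq n^{k-j/2}\Gamma$ sets $R$ of size $k-|I_1|$, disjoint from $I_1\cup I_2$, such that $\sigma'':=\sigma^{I_1\cup R}\in\Omega$. Each such $\sigma''$ is within distance $k$ of both $\sigma$ and $\sigma'$.

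Given $(\sigma,\sigma'')$, there are at most $2^k$ choices of $I_1$, and then $O_\preceq(n^d\Gamma)$ choices of $\sigma'\in\Omega$, by~\eqref{R1} with $d+1$ in place of $d$. The same holds with $\sigma$ and $\sigma'$ exchanged. Averaging the triangle inequality over $\sigma''$ gives $\cD_j\preceq n^{d+j/2-k}\cD(\varphi)$. Inserting this into~\eqref{Dj} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stab}, case (i)]
Here $M_1=M_2$, and we drop the index. Let $v:=\Im M=r|M|^2$ and $\cO:=\{|x|\le1\}$. On $\cO$ consider the golden rule generator
\[
\cL\varphi:=\cS[\bm1_\cO v]\,\varphi-\cS[\bm1_\cO v\varphi],
\]
which is self-adjoint and non-negative in $\ell^2(\cO,v)$. Let $\mathcal I:=\la\varphi,\cL\varphi\ra_v$ be its Dirichlet form. On $\Omega$ we have $\Gamma^{-1}\preceq v\preceq\Gamma^{-1}$. Hence $\mathcal I\succeq\cD(\varphi)/(n^k\Gamma)$, and $\cS[\bm1_\Omega v]\succeq\Gamma$ on $\cO$ by~\eqref{R3}. Comparing each point of $\cO$ with its neighbours in $\Omega$, and using $\cS[v]\preceq\Gamma$ and Lemma~\ref{lem:poinc}, we find for a suitable $c$ that
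\[
\Gamma\sum_\cO v|\varphi-c|^2\preceq\mathcal I+\sum_\Omega v\,\cS[v]\,|\varphi-c|^2\preceq\mathcal I .
\]
So the spectral gap $\lambda$ of $\cL$ satisfies $\lambda\succeq\Gamma$.

Let $t$ be the $v$-average of $f_0$ over $\cO$. Since $\sum_\cO v\le4^n\min_\cO v$, the Markov semigroup satisfies $\|e^{-s\cL}f\|_\infty\le2\min(1,2^ne^{-s\lambda})$. Therefore $\varphi:=\int_0^\infty e^{-s\cL}f\dd s$ solves $\cL\varphi=f$, and $|\varphi|\preceq\Gamma^{-1}$. Set
\[
F:=r\varphi\ \text{ on }\cO,\qquad F:=f+\cS[\bm1_\cO v\varphi]\ \text{ on }\cO^c .
\]
Then $|F|\preceq1$, and
\[
F-\cS[|M|^2F]-f=\bm1_\cO\bigl(r-\cS[\bm1_\cO v]\bigr)\varphi-\cS[\bm1_{\cO^c}|M|^2F].
\]
Outside $\cO$ we have $|M|\le2$ and $v\preceq\Gamma$. By~\eqref{dyson}, $r-\cS[\bm1_\cO v]=\eta+O_\preceq(\Gamma^{9/8})$. Hence the right side is $O_\preceq(\eta/\Gamma)=O_\preceq(\nu)$.

It remains to identify $t$. Let $q:=\bm1_\cO f_0\cdot(v-\pi\Gamma^{-1}\chi(x/\Gamma))$. By~\eqref{tent} we have $|\cS[q]|\preceq\Gamma^{5/4}$, and $\cS[q]$ vanishes outside $\Theta_{5k}$. Since $\sum_\cQ\cS[q]=\cS[1]\sum_\cQ q$, we get $|\sum_\cQ q|\preceq\Gamma^{1/4}|\Theta_2|$. The same holds with $1$ in place of $f_0$. By~\eqref{shell}, $|t-\la f_0\ra_{E_1}|\preceq\Gamma^{1/4}$.
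\end{proof}

\subsection{Dephasing}

\begin{proof}[Proof of Proposition~\ref{prop:stab}, case (ii)]
Let $\mathfrak m:=\overline{M_1}M_2$ and $\cT F:=\cS[\mathfrak mF]$. It suffices to show that
\begin{equation}\label{neumann}
\sum_{j\ge0}\|\cT^j\|_{\infty\to\infty}\preceq\nu^{-2}.
\end{equation}
If $T\ne\emptyset$, then $\cS[|\mathfrak m|]\preceq\Gamma$ by~\eqref{Smu}, and we are done. So let $T=\emptyset$ and $\omega:=E_2-E_1$. Since $\mu_1\mu_2\le\mu/|\omega|$, we have $\cS[|\mathfrak m|]\preceq\Gamma/|\omega|$. We may therefore assume that $\nu\Gamma\le|\omega|\preceq\Gamma$.

Put $r:=(r_1r_2)^{1/2}$ and $\cO:=\{|x_1|\le1/2\}$. We have $r\succeq\Gamma$ on $\cO$ and $|\mathfrak m|\le5$ outside $\cO$. By Cauchy--Schwarz and~\eqref{dyson},
\begin{equation}\label{super}
\cS[|\mathfrak m|r]\le\bigl(\cS[\Im M_1]\,\cS[\Im M_2]\bigr)^{1/2}\le r .
\end{equation}
Treating $\cO$ and $\cO^c$ separately, and using $r\ge\eta\ge\Gamma^2$, we deduce that $\cS[|\mathfrak m|]\preceq r/\Gamma$. Iterating~\eqref{super} then gives
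\begin{equation}\label{powerbd}
\sup_j\|\cT^j\|_{\infty\to\infty}\preceq1 .
\end{equation}

Write $\cT=r\,p\,\Phi\,r^{-1}$, where $\Phi:=\mathfrak m/|\mathfrak m|$ and $p\varphi:=r^{-1}\cS[|\mathfrak m|r\varphi]$. By~\eqref{super} the kernel $p$ is substochastic. It is self-adjoint in $\ell^2(\varpi)$ for the weight $\varpi:=|\mathfrak m|r^2$, and all norms below refer to this space. Since $p\bm1_{\cO^c}\preceq\Gamma^2/\eta$, Cauchy--Schwarz and reversibility give $\|\bm1_{\cO^c}p\|\le1/2$.

We claim that the phase $\Phi$ is not concentrated, in the sense that
\begin{equation}\label{phase}
\sum_{\sigma'}p(\sigma,\sigma')|\Phi(\sigma')-c|^2\succeq\nu^2\qquad\text{for all }\sigma\in\cO,\ c\in\mathbf C .
\end{equation}
Indeed, $|\Sigma_1-\Sigma_2|\le\Gamma|\omega|/\zeta^2$, so $M_1^{-1}-M_2^{-1}=\omega(1+O(\Gamma^{3/4}))$. It follows that
\[
\Im\Phi=\omega\,|M_1M_2|\bigl(r_2+O(\Gamma^{3/4}/|M_2|)\bigr).
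\]
On $\{|x_1|\le\Gamma\}$ this gives $|\Im\Phi|\succeq|\omega|/\Gamma\ge\nu$. On $\{|x_1-n^C\Gamma|\le\Gamma\}$, with a sufficiently large admissible $C$, the value of $|\Im\Phi|$ is at most half of the former lower bound. By~\eqref{R3} and~\eqref{apriori}, both sets have $p(\sigma,\cdot)$-mass $\succeq1$. This proves~\eqref{phase}.

Next, the quadratic form $\mathcal V(\varphi):=\|\varphi\|^2-\|p\varphi\|^2$ satisfies
\[
\mathcal V(\varphi)\ge\frac12\sum_{\sigma,\sigma',\sigma''}\varpi(\sigma)p(\sigma,\sigma')p(\sigma,\sigma'')|\varphi(\sigma')-\varphi(\sigma'')|^2 .
\]
Note that $|\varphi(\sigma')||\Phi(\sigma')-\Phi(\sigma'')|\le|\varphi(\sigma')-\varphi(\sigma'')|+|(\Phi\varphi)(\sigma')-(\Phi\varphi)(\sigma'')|$. Together with~\eqref{phase} this yields, for some $c_0\le1$ with $c_0\succeq\nu^2$,
\[
\mathcal V(\varphi)+\mathcal V(\Phi\varphi)\ge c_0\sum_\cO\varpi\,p|\varphi|^2\ge c_0\|\bm1_\cO\,p\Phi\varphi\|^2 .
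\]
Take $\varphi=p\psi$. By the spectral theorem $\mathcal V(\varphi)\le\mathcal V(\psi)$, so
\[
\|\psi\|^2-\|p\Phi p\psi\|^2=\mathcal V(\psi)+\mathcal V(\Phi\varphi)\ge c_0\bigl(\|p\Phi p\psi\|^2-\tfrac14\|\psi\|^2\bigr).
\]
Thus $\|p\Phi p\|\le1-c_0/8$. The functions $r$ and $\varpi$ are bounded above and below by powers of $n$, so $\|\cT^j\|_{\infty\to\infty}\le2^n(1-c_0/8)^{\lfloor j/2\rfloor}$. We use~\eqref{powerbd} for $j\le20n/c_0$ and the last bound for larger $j$. This gives~\eqref{neumann}.
\end{proof}

\section{Counting resonances: Proof of Propositions~\ref{prop:count}--\ref{prop:dyson}}\label{sec:count}

\subsection{A cancellation lemma}
The next lemma says that a sum over flips is small at all configurations simultaneously, provided that each summand is small after averaging over a single coupling.

\begin{lemma}\label{lem:canc}
Let $Y(\sigma)=s\sum_{i<j}\xi_{ij}\sigma_i\sigma_j$, with $0<s\le1$ and independent standard Gaussian variables $\xi_{ij}$. Let $2\le d\le k$. For $\sigma\in\cQ$ and $|S|\le d$ let $f_{\sigma,S}\colon\mathbf R\to\mathbf C$ be deterministic and bounded by one, with Lipschitz constants bounded by a fixed power of $n$. Put $e_{\sigma,S}:=\sup_y|\E f_{\sigma,S}(y+4s\xi_{12})|$. Then, with very high probability, for all $\sigma$,
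\[
\Bigl|\sum_{|S|\le d}f_{\sigma,S}\bigl(Y(\sigma^S)\bigr)\Bigr|\lesssim\sum_{|S|\le d}e_{\sigma,S}+n^{31d/32}.
\]
\end{lemma}

\begin{proof}
Sets of size at most one are negligible, so it suffices to consider the sum over $|S|=d$ for each $d\ge2$. With $y_0:=Y(\sigma)$ and $y_j:=Y(\sigma^{\{j\}})-Y(\sigma)$ we have
\begin{equation}\label{expand}
Y(\sigma^S)=y_0+\sum_{j\in S}y_j+4s\sum_{i<j\in S}\xi_{ij}\sigma_i\sigma_j .
\end{equation}
With very high probability all $|y_j|\le n^3$ for all $\sigma$. By the Lipschitz assumption we may replace $(y_0,\dots,y_n)$ by a point of a deterministic net of size $e^{O(n\log n)}$. It thus suffices to prove the bound for fixed $\sigma$ and deterministic $y_j$, with failure probability $2^{-2p}$, where $p:=\lceil n^{3/2}\rceil$. The summand $F_S$ then depends only on the variables $\xi_{ij}$ attached to the edges $\{i,j\}\subset S$.

Expand $\E|\sum_SF_S|^{2p}$ as a sum over tuples $(S_1,\dots,S_{2p})$. Call a member of the tuple \emph{private} if it contains an edge that lies in no other member. Integrating over one such edge for each private member bounds the term by the product of $e_{\sigma,S}$ over the private members.

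List the private members first, and then the others in either increasing or decreasing order of their index. Each edge of a non-private member occurs in an earlier member in at least one of these two lists. So in one of the lists, at least half of the non-private members have at least half of their edges in earlier members. These edges contain a matching of size $\lceil d/8\rceil$. Given the earlier members, the number of choices for such a set is therefore $O(n^d(p/n^2)^{d/8})=O(n^{15d/16})$. Summing over the $O(16^p)$ ways of assigning these roles, we get
\[
\E\Bigl|\sum_SF_S\Bigr|^{2p}\le\Bigl(C\sum_Se_{\sigma,S}+Cn^{31d/32}\Bigr)^{2p}.
\]
The claim follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of~\eqref{R1} and~\eqref{R2}]
It suffices to consider window centres in $\Gamma\mathbf Z\cap[-5n,5n]$, with slightly wider windows and Lipschitz majorants of their indicator functions. For~\eqref{R1} we condition on $h$ and apply Lemma~\ref{lem:canc} with $Y=U$. Here $e_{\sigma,S}\lesssim\Gamma/\kappa$ and $n^{-d/32}\le\Gamma$.

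For~\eqref{R2} we may assume $S\cap T'=\emptyset$, after replacing $\sigma$ by $\sigma^{S\cap T'}$. Then
\[
\cE(\sigma^{S\cup T'})-\cE(\sigma^S)=\cE(\sigma^{T'})-\cE(\sigma)+4\kappa\sum_{j\in S}\sigma_j\xi_j,\qquad\xi_j:=\sum_{i\in T'}K_{ij}\sigma_i ,
\]
where $K_{ji}:=K_{ij}$. The two resonance conditions thus confine $4\kappa\sum_{j\in S}\sigma_j\xi_j$ to a window of length $O(\Gamma)$. Fix this window, the set $T'$ and the spins in $T'$; there are polynomially many choices. The $\xi_j$ with $j\notin T'$ are independent Gaussian variables of variance at least one.

Let $N$ be the number of signed sets $(S,(\sigma_j)_{j\in S})$ that satisfy the constraint. Expand $N^p$ for fixed $p$. Each successive set either contains a new site, which costs a factor $O(\Gamma/\kappa)$ in probability, or is one of boundedly many sets. Hence $\E N^p\le C_p(n^k\Gamma/\kappa)^p$, and $N\preceq n^k\Gamma$ with very high probability.

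Now condition on $h$ and on the couplings that meet $T'$. Apply Lemma~\ref{lem:canc} on $[n]\setminus T'$ to the first resonance condition, with $f_{\sigma,S}:=0$ unless the signed set satisfies the constraint. The resulting bound is $O(N\Gamma/\kappa+n^{31k/32})=O_\preceq(n^k\Gamma^2)$.
\end{proof}

\subsection{Existence of resonances}
The difficulty in~\eqref{R3} is that the failure probability must beat $2^{-n}$, although there are only $n$ fields. We use the fields to reach the precision $\kappa$, and the couplings $K_{ij}$ to go from $\kappa$ to $\Gamma$.

Let $b:=\lfloor n^{1/10}\rfloor$. We call numbers $w_1,\dots,w_b$ \emph{rich} if there is an interval of length $6$ each of whose points is within $\kappa$ of a sum of exactly $d_0$ of them, with distinct indices.

\begin{lemma}\label{lem:rich}
There is $d_0=d_0(\alpha,L)$ with the following property. If $w_1,\dots,w_b\in[-3,3]$ are independent with densities bounded by $L$, then for large $n$ they are rich with probability at least $1-2^{-10b}$.
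\end{lemma}

\begin{proof}
Let $l:=\lceil10\alpha\rceil+1$, and define $c$ by $8Lc=2^{-66l}$. There is $p=p(c,l)$ such that the sum of any $p$ compact subsets of $[-3l-1,3l+1]$ of measure at least $c$ contains an interval of length $6$. This follows from the local central limit theorem for the uniform laws on these sets. It applies uniformly in the sets, since the variances are at least $c^2/12$ and the characteristic functions are bounded in $L^2$ and pointwise by $\exp(-c'\min(t^2,1))$. Put $d_0:=pl$.

Form $2p$ disjoint classes of indices, each consisting of $l$ groups of size $m:=\lfloor b/(2pl)\rfloor$. Within one class let $A_0:=[-\kappa/p,\kappa/p]$, and let $A_i$ be the union of the translates $A_{i-1}+w_j$ over $j$ in the $i$-th group. Reveal these translates one at a time. If $A'$ is the union of the previous ones, then
\[
\E|(A_{i-1}+w_j)\cap A'|\le L|A_{i-1}||A'| .
\]
So as long as $|A'|<c$, the next translate adds measure at least $|A_{i-1}|/2$, except with conditional probability at most $2Lc$. It follows that $|A_i|\ge\min(c,m|A_{i-1}|/4)$, except with probability at most $(8Lc)^{m/2}$.

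By the choice of $l$, we get $|A_l|\ge c$ except with probability at most $l(8Lc)^{m/2}$. The classes are independent and $mp\ge b/(3l)$. Hence the probability that more than $p$ of them fail is at most $(4l)^p(8Lc)^{b/(6l)}\le2^{-10b}$. Adding the sets $A_l$ of $p$ successful classes proves the lemma.
\end{proof}

\begin{proof}[Proof of~\eqref{R3}]
For a configuration $\sigma$ let $w_j:=\cE(\sigma^{\{j\}})-\cE(\sigma)$. As in~\eqref{expand},
\begin{equation}\label{flip}
\cE(\sigma^S)-\cE(\sigma)=\sum_{j\in S}w_j+4\kappa\sum_{i<j\in S}K_{ij}\sigma_i\sigma_j .
\end{equation}
Given $K$, the $w_j$ are independent with densities bounded by $L$, and $-\sigma_jw_j\in[0.9,2.1]$. Call $S$ a \emph{solution} if~\eqref{flip} is within $\Gamma/4$ of $y$. It suffices to count solutions for $y\in\frac\Gamma4\mathbf Z\cap[-d/2,d/2]$. By the choice of $\gamma_0$ we may assume that $d\ge20d_0^2$ and $d':=d-d_0\ge36\gamma$.

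\emph{Step 1: good blocks.} Fix $\lfloor n/b\rfloor$ disjoint blocks of $b$ sites. A block is \emph{good} for $\sigma$ if its $w_j$ are rich and $|K_{ij}|\le3\sqrt{\log n}$ for all pairs inside it. With very high probability the second condition fails for at most a quarter of the blocks. By Lemma~\ref{lem:rich} and conditional independence, the first condition fails for more than a quarter of them with probability at most $4^{-n}$. So, with very high probability, for every $\sigma$ at least half of the blocks are good.

\emph{Step 2: independent trials.} Let $q:=\lfloor\delta n/(10b)\rfloor$. A \emph{frame} for $\sigma$ consists of $3q$ disjoint sets $B^0_u,B^1_u,B^2_u$, indexed by $u\in\mathbf Z/q\mathbf Z$. The $B^0_u$ are blocks, and each $B^1_u$ and $B^2_u$ consists of $b$ up and $b$ down spins. The frame is good if all $B^0_u$ are good.

A \emph{trial} $(u,u')$ concerns sets $S=R_0\cup R_1\cup R_2$ with
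\[
R_0\subset B^0_{u+u'},\quad R_1\subset B^1_u,\quad R_2\subset B^2_{u'},\qquad|R_0|=d_0,\quad|R_1|=\lfloor d'/2\rfloor,\quad|R_2|=\lceil d'/2\rceil .
\]
We claim that, with very high probability, the following holds for all $\sigma,y,d$ and every good frame: at least $q^2b^{d'}\Gamma$ pairs $(R_1,R_2)$, counted over all trials, can be completed by some $R_0$ to a solution.

There are $e^{O(n\log n)}$ choices of $\sigma,y,d$ and the frame, and we fix one. The conditional density of $w$ given $K$ is at most $L^n$, on a box of volume at most $2^n$. At the price of a factor $(2L)^n$, we may therefore treat $w$ as a fixed point of this box and $K$ as Gaussian. We also condition on the couplings inside each of the $3q$ sets, assuming that they are bounded by $\log n$ and that the frame is good. Different trials use disjoint sets of the remaining couplings, so they are independent.

Consider one trial, and let $y_*$ be the centre of the interval provided by its block, so that $|y_*|\le3d_0$. Choose the sites of $R_1$ and $R_2$ one by one, always with the sign that moves the running sum of the $w_j$ towards $y-y_*$. Since $0.9d'\ge d/2+3d_0$, this produces $N\gtrsim b^{d'}$ pairs $(R_1,R_2)$ whose sum is within $2.1$ of $y-y_*$.

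For each such pair, richness provides $R_0$ such that $\sum_{j\in S}w_j$, together with the pair terms inside $R_1$ and inside $R_2$, is within $\kappa$ of $y$. Then~\eqref{flip} equals $y+4\kappa(t_S+\xi_S)$. Here $|t_S|\le2d_0^2\sqrt{\log n}$ is fixed, and $\xi_S$ is the signed sum of the couplings between different $R_i$. It is a centred Gaussian variable with variance between $d^2/8$ and $d^2$. Hence
\[
n^{-1/10}\,\Gamma/\kappa\le\mathbf P(S\text{ is a solution})\lesssim\Gamma/\kappa .
\]
For two different pairs, $\xi_S$ contains a coupling that is absent from $\xi_{S'}$. So both are solutions with probability $O(\Gamma^2/\kappa^2)$. Since $N\Gamma/\kappa\ge1$, the Paley--Zygmund inequality shows that, with probability $\gtrsim n^{-1/5}$, the trial yields $\gtrsim n^{-1/10}b^{d'}\Gamma/\kappa$ solutions.

By Chernoff's bound, $\gtrsim q^2n^{-1/5}$ trials succeed, except with probability $\exp(-cn^{8/5})$. This beats the union bound. Since $\kappa\le n^{-3}$, the claim follows.

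\emph{Step 3: averaging over frames.} Let $\sigma$ be balanced. Fix $q$ good blocks disjoint from $T'$. Choose the sets $B^1_u,B^2_u$ uniformly at random among the remaining sites outside $T'$, which include at least $\delta n/2$ spins of each sign. Let $N'$ be the number of sets of $d'$ remaining sites that can be completed to a solution by $d_0$ sites of the fixed blocks. A given set of $d'$ sites lies in $B^1_u\cup B^2_{u'}$ with probability $O((b/n)^{d'})$. Step 2 therefore gives
\[
q^2b^{d'}\Gamma\lesssim N'q^2(b/n)^{d'} .
\]
So there are $\gtrsim n^{d-d_0}\Gamma$ solutions disjoint from $T'$. Since $d_0$ is admissible, this is~\eqref{R3}.
\end{proof}

\subsection{The approximate Dyson equation}

\begin{proof}[Proof of Proposition~\ref{prop:dyson}]
We use the following observation. If $\Xi,\Xi'$ are matrices with negative definite imaginary parts, then $(y+\Xi)^{-1}=\ii\int_0^\infty e^{-\ii u(y+\Xi)}\dd u$ for real $y$, and $\|e^{-\ii u\Xi}-e^{-\ii u\Xi'}\|\le u\|\Xi-\Xi'\|$. Hence, for a standard Gaussian $\xi$,
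\begin{equation}\label{smooth}
\bigl\|\E\bigl[(y+4s\xi+\Xi)^{-1}-(y+4s\xi+\Xi')^{-1}\bigr]\bigr\|\le\|\Xi-\Xi'\|\int_0^\infty ue^{-8s^2u^2}\dd u\le\frac{\|\Xi-\Xi'\|}{s^2}.
\end{equation}
We apply Lemma~\ref{lem:canc} below to functions bounded by $\Gamma^{-2}$. Its last error term then contributes $O(\Gamma^{-1}n^{-k/32})$ to $\cS$, which is negligible.

By Lipschitz continuity it suffices to prove~\eqref{dyson} for fixed $a$ and $t$. First let $T=\emptyset$. Condition on $h$ and $U'$, and write
\[
\bM_a=(U''+\Xi)^{-1},\qquad\mathbf N:=\diag(x_1-\ii\Gamma,x_2-\ii\Gamma)^{-1}=(U''+\Xi')^{-1}.
\]
The matrices $\Xi(\sigma),\Xi'(\sigma)$ are now deterministic, and $\|\Xi-\Xi'\|\preceq\Gamma$. By~\eqref{Z}, configurations at which $\Im\Xi\le-\eta/2$ fails lie outside $\mathcal Z$. There $\|\bM_a-\mathbf N\|\preceq\Gamma$, so they contribute $O_\preceq(\Gamma^2)$ to $\cS[\bM_a-\mathbf N]$. To the other configurations we apply Lemma~\ref{lem:canc} entrywise, with $Y=U''$. By~\eqref{smooth},
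\[
\|\cS[\bM_a-\mathbf N]\|\preceq\Gamma\cdot\Gamma/s_0^2=\Gamma^{5/4}.
\]
Next, condition only on $h$ and use Lemma~\ref{lem:canc} with $Y=U$. By~\eqref{smooth},
\[
\bigl|\cS\bigl[(x_i-\ii\Gamma)^{-1}-(x_i-\ii\zeta)^{-1}\bigr]\bigr|\lesssim\Gamma\zeta/\kappa^2\preceq\Gamma^{9/8}.
\]
Finally, $|\cS[(x_i-\ii\zeta)^{-1}]-\Sigma_i|\le\Gamma\|U''\|/\zeta^2\preceq\Gamma^{9/8}$. These three bounds prove~\eqref{dyson} for $T=\emptyset$.

Since $\cS$ commutes with the flip of $T$, they also prove it for $T\ne\emptyset$ and $a=0$. For $T\neq\emptyset$ and general $a$, the bounds~\eqref{Ma} and~\eqref{Smu} give $\|\cS[\bM_a-\bM_0]\|\preceq|a|\Gamma\le\Gamma^2$.

For~\eqref{tent} we again condition on $h$ and $U'$. As functions of $x_1$, both $\pi^{-1}\Im M_1$ and $\Gamma^{-1}\chi(x_1/\Gamma)$ are probability densities. Their Fourier transforms differ by $O_\preceq(\Gamma|u|)$ at frequency $u$. The Gaussian average of their difference is therefore $O_\preceq(\Gamma/s_0^2)$, and Lemma~\ref{lem:canc} with $Y=U''$ applies as before.
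\end{proof}

\appendix
\section{Equivalence of ensembles: Proof of Lemma~\ref{lem:ens}}\label{app}

The numerator and the denominator of $\la A\ra_E$ have $E$-derivatives bounded by $|\Theta_2|/\Gamma$. So~\eqref{lip} follows from~\eqref{shell}.

For the second claim, note that both states are diagonal. It thus suffices to treat the polynomially many monomials $f=\prod_{j\in\Delta}\sigma_j$ with $|\Delta|\le\ell$. On $\bulk$ we have $|\beta(E)|\lesssim1$. By~\eqref{lip} we may fix a bounded deterministic $\beta\in\Gamma^4\mathbf Z$ and take $E=\la H_0\ra^\beta$.

Write $e^{\beta x}\chi(x/\Gamma)=\int\hat\chi(u)e^{\ii ux}\dd u$. Then $\int|\hat\chi|\lesssim1$, and $\hat\chi(u)=\frac\Gamma{2\pi}(1+O(\Gamma))$ for $|u|\le1$. We have
\begin{equation}\label{ratio}
\la f\ra_E=\frac{\int\hat\chi(u)\phi_f(u)\dd u}{\int\hat\chi(u)\phi_1(u)\dd u},\qquad\phi_f(u):=\bigl\la fe^{(\ii u-\beta)U}e^{\ii u(H_0-E)}\bigr\ra^\beta .
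\end{equation}
Let $p_j:=(2\cosh(\beta h_j/2))^{-2}\gtrsim1$ be the product of the two Gibbs weights at site $j$. Expand $|\phi_f|^2$ as a sum over pairs of configurations, and average over $h$ at fixed $K$. Since the $h_j$ have bounded densities,
\[
\E_h|\phi_f(u)|^2\lesssim\prod_j\bigl(1-2\E p_j+2|\E p_je^{\ii uh_j}|\bigr)\le e^{-cn\min(u^2,1)} .
\]
By Markov's inequality, with very high probability the region $|u|>n^{-1/3}$ contributes at most $\exp(-c'n^{1/3})$ to both integrals in~\eqref{ratio}.

For $|u|\le n^{-1/3}$ we may drop $U$ at the cost $O(n^{-1}\log n)$. The remaining expectation factorizes over the sites. With $\varsigma^2$ denoting the variance of $H_0$ in the Gibbs state, which is of order $n$, we obtain
\[
\phi_1(u)=e^{-\varsigma^2u^2/2+O(n|u|^3)}+O\Bigl(\frac{\log n}n\Bigr),\qquad\phi_f(u)-\la f\ra^\beta\phi_1(u)=O\Bigl(|u|e^{-cnu^2}+\frac{\log n}n\Bigr).
\]
Thus the denominator in~\eqref{ratio} is $\gtrsim\Gamma n^{-1/2}$, and the numerator differs from $\la f\ra^\beta$ times the denominator by $O(\Gamma/n)$. This completes the proof.\qed

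\end{document}
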